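\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\E}{E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\sC}{\mathsf C}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}

\title{Minimum permanents and the conjectures of Ryser and Minc: the case of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the class $\Lambda_n^k$ of $n\times n$ zero-one matrices with $k$ ones in every row and column. Ryser conjectured in 1960 that if $\Lambda_n^k$ contains incidence matrices of symmetric designs, then one of them has the smallest permanent in the class. Minc conjectured that the minimum of $\per(A/k)$ over $\Lambda_n^k$ decreases with $k$. We prove both conjectures for all sufficiently large $n$, with no restriction on $k$. In Ryser's problem we show further that every minimizer is a design; this includes the case of projective planes. We also prove that the minimum of $\per(A/k)$ is asymptotic to $n!\,n^{-n}e^{(n-k)/2k}$ whenever $k/\sqrt n\to\infty$. The proofs express the logarithm of the permanent through signed cycles. The main new ingredient is a lower bound in terms of signed $4$-cycles which needs no assumption of expansion.
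\end{abstract}

\section{Introduction}
The permanent of a zero-one matrix counts the perfect matchings of a bipartite graph. How small this number can be for a regular graph is an old question, with connections to Latin rectangles, the dimer model and approximate counting. Egorychev \cite{Eg} and Falikman \cite{Fa} proved van der Waerden's conjecture that a doubly stochastic matrix of order $n$ has permanent at least $n!/n^n$. Much less is known about the minimizers among zero-one matrices.

\begin{definition}
Let $\Lambda_n^k$ be the set of $n\times n$ zero-one matrices with all row and column sums equal to $k$, and put $\mu(n,k)=\min\{\per(A/k):A\in\Lambda_n^k\}$. A matrix in $\Lambda_n^k$ is a \emph{design} if all pairs of distinct rows have the same inner product.
\end{definition}

Thus designs are the incidence matrices of symmetric $(n,k,\lambda)$ designs, such as projective planes and Hadamard designs. The following are Conjectures 5 and 6 in the list of Minc \cite{Minc}. The first is due to Ryser \cite{Ry}.

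\begin{conjecture}\label{conj}
i) If $\Lambda_n^k$ contains a design, then the minimum of the permanent on $\Lambda_n^k$ is attained at a design.\\
ii) For every $n$, the number $\mu(n,k)$ is decreasing in $k$.
\end{conjecture}

Both statements have been checked for small orders; see the survey of Cheon and Wanless \cite{CW}. Wanless \cite{Wa} also proved part ii) for sufficiently sparse and for sufficiently dense matrices. As far as we know, both parts have otherwise remained open.

The standard lower bounds are those of Schrijver \cite{Sch},
\begin{equation}\label{schrijver}
\mu(n,k)\ge (1-1/k)^{(k-1)n},
\end{equation}
and of Gurvits \cite{Gu}, $\mu(n,k)\ge k!\,k^{-k}(1-1/k)^{(k-1)(n-k)}$. They are far too weak for Conjecture \ref{conj}. For $k\ge\sqrt n$ the second bound turns out to miss a factor of order $\sqrt{n/k}$, whereas one switching applied to a design changes its permanent by a factor of only $1+O(k^{-3})$. More precise formulas exist under additional assumptions. Godsil and McKay \cite{GM} treated complements of sparse graphs. McCullagh \cite{McC} gave a determinantal approximation for matrices with entries of order $1/n$ and a spectral gap, and Li \cite{Li} sharpened it for matrices close to the constant one. These do not cover projective planes, and they do not exclude a minimizer with poor expansion.

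We start from an idea of Banerjee \cite{Ba}. He showed for the dense planted partition model that the log likelihood ratio is asymptotically a linear combination of \emph{signed cycles}, that is, cycle counts of the centered adjacency matrix. Up to normalization the permanent is also a likelihood ratio, that of a planted perfect matching (compare Wee and Mao \cite{WM}). We use the signed cycle description for individual graphs in place of random ones. The first signed cycle that depends on the graph has length four and a positive coefficient, and designs are exactly its minimizers.

Two things are needed to turn this into a proof. The first is an expansion that is accurate beyond order $k^{-3}$, down to $k\approx\sqrt n$. The second is a lower bound showing that the expansion applies to every minimizer. For the latter we follow the difference between the entropy of a random matching and its Bethe approximation while the columns are removed one by one. That this difference is nonnegative is known from work of Gurvits \cite{Gu2}, Csikv\'ari \cite{Cs} and Lelarge \cite{Le}. We show that it contains the contribution of the cycles.

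Section \ref{sec:results} states the results. Section \ref{sec:match} contains correlation estimates for random matchings, and Section \ref{sec:cycles} the signed cycle expansion. The lower bound is proved in Section \ref{sec:lower}. Sections \ref{sec:ryser} and \ref{sec:minc} treat the two parts of Conjecture \ref{conj}. A zero-freeness lemma is proved in the Appendix.

\section{Our results}\label{sec:results}
We write $J$ for the all-ones matrix, $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. For $A\in\Lambda_n^k$ put
\[
\bar A=\frac Ak,\qquad X=\bar A-\frac Jn,\qquad \cL(A)=\frac{\per \bar A}{n!/n^n}\ge1,\qquad \sC_{2\ell}(A)=\tr (X^TX)^\ell .
\]
We call $\sC_{2\ell}$ the signed cycle of length $2\ell$. Unlike in \cite{Ba}, vertices may repeat. Further let
\[
\nu=\frac n{k^2},\qquad \varphi(n,k)=\frac n{2k}-\frac12-\frac\nu3 .
\]
There is an absolute constant $n_0$ such that the following three theorems hold for all $n\ge n_0$.

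\begin{theorem}\label{thm:ryser}
If $\Lambda_n^k$ contains a design, then every matrix of minimum permanent in $\Lambda_n^k$ is a design.
\end{theorem}

\begin{theorem}\label{thm:minc}
$\mu(n,1)>\mu(n,2)>\dots>\mu(n,n)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $\sqrt n/\log n\le k\le n$.\\
i) Every $A\in\Lambda_n^k$ satisfies
\[
\log\cL(A)\ge\varphi(n,k)+\tfrac14\min\{\sC_4(A),\log^3n\}-n^{-1/100}.
\]
ii) Some $A\in\Lambda_n^k$ satisfies $\log\cL(A)\le\varphi(n,k)+0.53\,\nu+n^{-1/100}$.\\
In particular, $\mu(n,k)\sim n!\,n^{-n}e^{(n-k)/2k}$ when $k/\sqrt n\to\infty$.
\end{theorem}

We do not compute $n_0$, and we do not settle Conjecture \ref{conj} for the finitely many smaller orders. Below, $n$ is always large, and $C,c$ denote positive constants that do not depend on $n$, $k$ or the matrix.

\section{A result on random matchings}\label{sec:match}
Let $G$ be a bipartite graph with edge weights $t_e\ge0$. The vertices on its two sides are called rows and columns. Choose a matching $M$, not necessarily perfect, with probability $Z(G)^{-1}\prod_{e\in M}t_e$. Let $h_S=Z(G-S)/Z(G)$ be the probability that all vertices of $S$ are unmatched. The edge $uw$ is used with probability $\beta_{uw}=t_{uw}h_{uw}$. For a vertex $v$, we regard $t_v$ and $\beta_v$ as vectors indexed by the opposite side.

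For distinct $x,x'$ on the same side, and for $v,x$ on opposite sides, define
\[
\kappa_{xx'}=1-\frac{h_{xx'}}{h_xh_{x'}},\qquad \kappa_{xx}=1,\qquad \rho_{vx}=1-\frac{h_vh_x}{h_{vx}} .
\]
This gives matrices $\kappa_\row,\kappa_\col$. The vectors $h_\row,h_\col$ have entries $h_x$. A superscript $v$ refers to the graph $G-v$. Put
\[
\delta_v=\beta_v^T\kappa^v\beta_v,\qquad \theta_x=1-\sum_{x'}\kappa_{xx'}h_{x'} .
\]

Fix one side, and let $v$ range over the other. The generating polynomial of the unmatched vertices on the fixed side is $P_G(\xi)=\prod_v(1+\partial_{t_v})\prod_x\xi_x$. It is stable, that is, nonzero when all $\operatorname{Im}\xi_x>0$ \cite{HL}. A stable polynomial with nonnegative coefficients has a stable homogenization \cite[Theorem 4.5]{BBL}, and is therefore log-concave on the positive orthant. Put $\psi_G=\log P_G$ and evaluate all derivatives at $\xi=\one$. Then
\[
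\cB_G(p,q):=-\partial_p\partial_q\psi_G=\sum_{x,x'}p_xh_x\kappa_{xx'}h_{x'}q_{x'}
\]
is positive semidefinite, and so are $\kappa_\row$ and $\kappa_\col$. The side in use will be clear from the arguments of $\cB$. The next lemma is a quantitative form of the barrier lemma of Marcus, Spielman and Srivastava \cite{MSS}.

\begin{lemma}\label{lem:third}
For vectors $p,q\ge0$ we have $\cB_G(p,q)\ge0$ and
\[
0\le\partial_p^2\partial_q\psi_G\le2\,\cB_G(p,p)^{1/2}\cB_G(p,q).
\]
In particular, the entries of $\kappa_\row$ and $\kappa_\col$ are nonnegative.
\end{lemma}
\begin{proof}
By continuity we may assume $p>0$. The polynomial $P_G(\one+sp)$ has only real negative zeros $-\lambda_a$, and $\cB_G(p,p)=\sum_a\lambda_a^{-2}$. By stability, the real rational function $f(s)=(\partial_q\psi_G)(\one+sp)$ maps the upper half-plane into the closed lower half-plane. It is also nonnegative for $s>0$. Hence $f(s)=r_0+\sum_ar_a/(s+\lambda_a)$ with all $r_a\ge0$. Now $\cB_G(p,q)=\sum_a r_a\lambda_a^{-2}$ and $\partial_p^2\partial_q\psi_G=2\sum_a r_a\lambda_a^{-3}$.
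\end{proof}

We record what happens when one vertex is deleted. Since $\psi_G=\psi_{G-v}+\log(1+\partial_{t_v}\psi_{G-v})$ and $1+\partial_{t_v}\psi_{G-v}=1/h_v$, we have
\begin{align}
\partial_q\psi_G&=\partial_q\psi_{G-v}-h_v\cB_{G-v}(t_v,q),\label{ins1}\\
\cB_G(p,q)&=\cB_{G-v}(p,q)+h_v^2\cB_{G-v}(t_v,p)\cB_{G-v}(t_v,q)-h_v\partial_{t_v}\partial_p\partial_q\psi_{G-v}.\label{ins2}
\end{align}
Note that $\delta_v=h_v^2\cB_{G-v}(t_v,t_v)$. Taking for $q$ in \eqref{ins1} a coordinate vector gives $\rho_{vx}=(\kappa^v\beta_v)_x$. With the Cauchy--Schwarz inequality this yields
\begin{equation}\label{rho}
\beta_{vx}\le\rho_{vx}\le\sqrt{\delta_v},\qquad \delta_v=\sum_x\beta_{vx}\rho_{vx}<1 .
\end{equation}
Taking $q=t_v$ gives
\begin{equation}\label{hv}
1+\partial_{t_v}\psi_G=(1-\delta_v)/h_v .
\end{equation}
From \eqref{ins2} and Lemma \ref{lem:third} we get, for $p,q\ge0$,
\begin{align}
(1-\sqrt{\delta_v})^2\,\cB_{G-v}(t_v,q)&\le\cB_G(t_v,q)\le(1+\delta_v)\,\cB_{G-v}(t_v,q),\label{cmp1}\\
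(1-2\sqrt{\delta_v})\,\cB_{G-v}(p,p)&\le\cB_G(p,p)\le(1+\delta_v)\,\cB_{G-v}(p,p).\label{cmp2}
\end{align}
If $x$ lies on the side of the variables, then $\psi_{G-x}=\psi_G+\log\partial_x\psi_G$. The same differentiation, with $\cB_G(e_x,e_x)=h_x^2$, shows that
\begin{equation}\label{cmp3}
\cB_{G-x}(p,p)\le\cB_G(p,p)+h_x^{-2}\cB_G(e_x,p)^2\le2\,\cB_G(p,p).
\end{equation}
Finally, the number of unmatched rows minus the number of unmatched columns is constant. Comparing its expectation with its expectation given that $v$ is unmatched, we find
\begin{equation}\label{theta}
\theta_v=\sum_x(h^v_x-h_x)=h_v\cB_{G-v}(t_v,\one)\ge0,
\end{equation}
where $x$ ranges over the side opposite to $v$.

\begin{lemma}\label{lem:dyson}
Suppose that $\delta_v\le\delta$ for all vertices $v$, where $\delta$ is below a small absolute constant. Put $\eta=\sqrt\delta$.\\
i) For every vertex $j$, all vertices $v$ and edges $e$ of $G-j$ satisfy $\delta_v^j=O(\delta)$, $h_v^j=(1+O(\eta))h_v$ and $\beta_e^j=(1+O(\eta))\beta_e$.\\
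ii) Let $\Gamma=\beta\kappa_\col\beta^T$. For distinct rows $u,u'$,
\[
\kappa_{uu'}=(1+O(\eta))\Gamma_{uu'},\qquad\Gamma_{uu}=O(\delta),\qquad\theta_u=(1+O(\eta))\,\beta_u^T\kappa_\col h_\col .
\]
The same holds with rows and columns exchanged.
\end{lemma}
\begin{proof}
i) In any weighted graph put $\tilde\delta_v=\cB_G(t_v,t_v)/(1+\partial_{t_v}\psi_G)^2$. By \eqref{hv} and \eqref{cmp1},
\begin{equation}\label{tilde}
\frac{\delta_v}4\le\frac{\delta_v}{(1+\sqrt{\delta_v})^2}\le\tilde\delta_v\le\frac{(1+\delta_v)\delta_v}{(1-\delta_v)^2}.
\end{equation}
Say that $j$ is a column. For every row $u$, \eqref{rho} gives $h_u^j=(1+O(\eta))h_u$. For a column $w\ne j$, this and \eqref{cmp2} show that deleting $j$ changes both the numerator and the denominator of $\tilde\delta_w$ by a factor $1+O(\eta)$. So $\delta_w^j=O(\delta)$ by \eqref{tilde}, and then $h_w^j=(1+O(\eta))h_w$ by \eqref{hv}.

For a row $u$, deleting $j$ at most doubles the numerator of $\tilde\delta_u$, by \eqref{cmp3}. The denominator becomes the square of
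\[
1+\sum_{w\ne j}t_{uw}h_w^j=(1+O(\eta))\Big(\frac{1-\delta_u}{h_u}-t_{uj}h_j\Big),
\]
and $t_{uj}h_j\le\beta_{uj}/h_u\le\eta/h_u$. So $\delta_u^j=O(\delta)$. The claim about edges follows from $\beta_{uw}=t_{uw}h_uh_w/(1-\rho_{uw})$ and \eqref{rho}, applied in $G$ and in $G-j$.

ii) Let $H=G-u-u'$. Expanding $P_G=(1+\partial_{t_u})(1+\partial_{t_{u'}})P_H$ gives
\[
\kappa_{uu'}=\frac{\cB_H(t_u,t_{u'})}{(1+\partial_{t_u}\psi_H)(1+\partial_{t_{u'}}\psi_H)}=h_u^{u'}h_{u'}^u\,\cB_H(t_u,t_{u'}).
\]
By i) and two applications of \eqref{cmp1}, this equals $(1+O(\eta))h_uh_{u'}\cB_G(t_u,t_{u'})$. Since $h_ut_{uw}h_w=(1+O(\eta))\beta_{uw}$, it equals $(1+O(\eta))\Gamma_{uu'}$. The other two claims follow in the same way from \eqref{cmp1} with $q=t_u$ and $q=\one$, using \eqref{theta}.
\end{proof}

We can now prove the main result of this section. For a nonnegative matrix $\beta$, let $W_\ell(\beta)$ be the total weight of the closed walks $j,u_1,w_2,u_2,\dots,w_\ell,u_\ell,j$ which start at a column $j$ and satisfy $u_1\ne u_\ell$ and $w_2,\dots,w_\ell\ne j$. The weight of a walk is the product of the $\beta_e$ along it. For a column $j$ put
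\[
g_j=\beta_j^T(\kappa^j-I)\beta_j=\sum_u\beta_{uj}(\rho_{uj}-\beta_{uj}).
\]

\begin{proposition}\label{prop:gain}
Assume the hypothesis of Lemma \ref{lem:dyson}, and let all $\beta_e\le\alpha$.\\
i) With $N_\row=\sum_uh_u$ and $N_\col=\sum_{w\ne j}h_w$,
\[
g_j\ge\frac{\big(\sum_u\beta_{uj}(1-h_u)\big)^2-C\eta}{(\sqrt{N_\row}+\sqrt{N_\col})^2}-C\delta\alpha .
\]
ii) $\sum_jg_j\ge\sum_{\ell\ge2}(1-C\eta)^\ell\,W_\ell(\beta)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:dyson} i), we may apply part ii) of that lemma in $G-j$.

i) Let $b=\beta_j$, and let all other quantities refer to $G-j$ for the moment. Since $\sum_ub_u^2\le\alpha$, we have $g_j\ge(1-C\eta)\,b^T\Gamma b-C\delta\alpha$. Apply the Cauchy--Schwarz inequality for the form $\kappa_\col$ to the vectors $\beta^Tb$ and $f=\beta^Th_\row+h_\col$. Their inner product is
\[
b^T\Gamma h_\row+\sum_ub_u\beta_u^T\kappa_\col h_\col\ge(1-C\eta)\sum_ub_u\big((1-\theta_u-h_u)+\theta_u\big).
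\]
Since all $\theta_x\ge0$, we have $h_\col^T\kappa_\col h_\col\le N_\col$ and $h_\row^T\Gamma h_\row\le(1+C\eta)N_\row$. So the norm of $f$ is at most $(1+C\eta)(\sqrt{N_\row}+\sqrt{N_\col})$. Returning from $G-j$ to $G$ changes each $h_x$ by a factor $1+O(\eta)$, and i) follows.

ii) Let $\beta'$ be the matrix $\beta$ of $G$ with column $j$ deleted, and let $\zeta=1-C\eta$. Lemma \ref{lem:dyson} gives the entrywise inequalities
\[
\kappa^j_\row\ge\zeta I+\zeta\beta'\kappa^j_\col\beta'^T,\qquad\kappa^j_\col\ge\zeta I+\zeta\beta'^T\kappa^j_\row\beta' .
\]
Iterating, $\kappa^j_\row\ge\sum_{i\ge0}\zeta^{i+1}(\beta'\beta'^T)^i$ entrywise. Insert the off-diagonal entries into $g_j$ and sum over $j$.
\end{proof}

\section{Signed cycles and the expansion of the permanent}\label{sec:cycles}
Let $m_X(z)=\sum_Mz^{|M|}\prod_{e\in M}X_e$, where $M$ ranges over all matchings of $K_{n,n}$. Let $T$ have the Gamma density $t^ne^{-t}/n!$. Expanding $\per(J/n+X)$ and using $\E T^{-j}=(n-j)!/n!$ gives the identity, also used in \cite{Li},
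\begin{equation}\label{gamma}
\cL(A)=\E\,m_X(n/T).
\end{equation}

For a bipartite multigraph $F$, let $\hom(F,X)$ be the sum of $\prod_{e\in F}X_e$ over all labellings of the vertices of $F$ by $\{1,\dots,n\}$. The indicator that $u_1,\dots,u_j$ are distinct is $\sum_{\pi\in S_j}\sgn\pi\prod_a1\{u_a=u_{\pi(a)}\}$. By the exponential formula, as in \cite{McC,Li}, the formal series $\log m_X(z)=\sum_jc_j(X)z^j$ therefore has coefficients
\begin{equation}\label{diagram}
c_j(X)=\frac1{j!}\sum_{\pi,\pi'}\sgn\pi\,\sgn\pi'\,\hom(F_{\pi,\pi'},X).
\end{equation}
Here $F_{\pi,\pi'}$ has edge set $\{1,\dots,j\}$, its rows are the cycles of $\pi$ and its columns are the cycles of $\pi'$. The sum is over the pairs $\pi,\pi'\in S_j$ for which it is connected. Since $X$ has zero line sums, every graph with a leaf contributes zero. The cycles contribute $\sum_\ell z^{2\ell}\sC_{2\ell}(A)/2\ell$.

The entries of $X$ are at most $1/k$ in absolute value, and their absolute values sum to at most $2$ along any line. Summing along a spanning tree shows that a connected $F$ with cyclomatic number $g$ satisfies
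\begin{equation}\label{tree}
|\hom(F,X)|\le C_F\,nk^{-g}.
\end{equation}
If $F$ is leafless and $g=2$, then $F$ is a theta graph, a figure-eight or a dumbbell. Write $Q_a$ for an alternating product of $a$ factors $X$ and $X^T$, and $f_a$ for its diagonal. Then $\hom(F,X)$ is respectively
\begin{equation}\label{g2}
\sum_{u,v}(Q_a)_{uv}(Q_b)_{uv}(Q_c)_{uv},\qquad f_a^Tf_b,\qquad f_a^TQ_cf_b .
\end{equation}
The lines of $X$ have squared length at most $1/k$. So the entries of $Q_a$ are at most $\|X\|^{\max(a-2,0)}/k$ in absolute value.

The convergence of the series is controlled by the following lemma. Its proof is in the Appendix.

\begin{lemma}\label{lem:zero}
For every $\gamma>0$ there is $\gamma'>0$ with the following property. If $\|X\|\le n^{-\gamma}$, then $0<|m_X(z)|\le e^{Cn}$ for all complex $z$ with $|z|\le n^{\gamma'}$.
\end{lemma}

\begin{proposition}\label{prop:exp}
Fix $\gamma>0$ and $0<\varepsilon\le1/2$. Let $k\ge\sqrt n/\log n$, $p=k/n$ and $\|X\|\le n^{-\gamma}$.\\
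i) There is $j_0=j_0(\gamma)$ such that $\log m_X(z)=\sum_{j\le j_0}c_j(X)z^j+O(n^{-10})$ for $|z|\le2$. Moreover,
\[
\cL(A)=\E\big[m_X(n/T);\,|n/T-1|\le\varepsilon\big]+O(e^{-cn}).
\]
ii) For $1/2\le z\le2$,
\begin{align*}
\log m_X(z)={}&\frac{z^2}2\Big(\frac nk-1\Big)+\frac{2z^3}3\nu(1-p)(1-2p)+z^4\Big(\frac{\sC_4(A)}4-\frac32\nu(1-p)^2\Big)\\
&+O\big(n^{-\gamma}(\nu+\sC_4(A))+\nu/k\big).
\end{align*}
iii) If $\|X\|\le n^{-1/5}$ and $\sC_4(A)\le3\nu$, then $\log\cL(A)=\varphi(n,k)+\frac14\sC_4(A)+O(n^{-1/10})$.
\end{proposition}
\begin{proof}
i) Lemma \ref{lem:zero} and the Borel--Carath\'eodory inequality give $|c_j|\le Cn^{1-\gamma'j}$. This proves the first claim, and shows that $|m_X(z)|\le e^{o(n)}$ for $|z|\le10$. As $m_X$ has degree at most $n$, the maximum principle gives $|m_X(z)|\le e^{o(n)}(z/10)^n$ for $z\ge10$. The second claim now follows from \eqref{gamma}, because $\E(n/10T)^n\le(e/10)^n$ and $\Pr(|n/T-1|>\varepsilon)\le e^{-cn}$.

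ii) By \eqref{diagram}, $c_1=0$, $c_2=\frac12\sum X_{uw}^2$, $c_3=\frac23\sum X_{uw}^3$ and
\begin{equation}\label{c4}
c_4=\frac14\sC_4(A)-\frac34\sum_u\Big(\sum_wX_{uw}^2\Big)^2-\frac34\sum_w\Big(\sum_uX_{uw}^2\Big)^2+\frac32\sum X_{uw}^4 .
\end{equation}
Each line of $X$ has $k$ entries $1/k-1/n$ and $n-k$ entries $-1/n$. This gives the displayed terms, and $\sum X_{uw}^4=O(\nu/k)$. Now let $5\le j\le j_0$. A cycle contributes at most $\|X\|^2\sC_4(A)$. Graphs with $g\ge3$ contribute $O(\nu/k)$ by \eqref{tree}. For $g=2$, each expression in \eqref{g2} is at most $\|X\|\nu$ in absolute value. For the theta graph, use the entry bound for the shortest path and $\|Q_a\|_F\le\|X\|^{a-1}\sqrt{n/k}$ for the other two.

iii) Write $T=n+\xi\sqrt n$ and $b=(n/k-1)/\sqrt n\le\log n$. By ii), for $|n/T-1|\le1/2$,
\[
\log m_X(n/T)=\frac n{2k}-\frac12-\frac56\nu+\frac{\sC_4(A)}4-b\xi+O\Big(\Big(n^{-1/5}+\frac{\xi^2}{\sqrt n}\Big)\log^2n\Big).
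\]
The last two terms are $O(1+|\xi|\log n)$ on this range, and $\xi$ has density $O(e^{-c\xi^2})$ there. So the part $|\xi|>\log^2n$ is negligible. On the rest, the density of $\xi$ is the standard normal one up to a factor $1+O(n^{-1/3})$. Integration thus adds $b^2/2=\nu/2+O(1/k)$ to the logarithm.
\end{proof}

\begin{lemma}\label{lem:circ}
For $k\ge\sqrt n/\log n$ there is $A\in\Lambda_n^k$ with $\|X\|\le n^{-1/5}$ and $\sC_4(A)\le2.1\,nd^2/k^4$, where $d=\min(k,n-k)$.
\end{lemma}
\begin{proof}
Let $S$ be a uniform $d$-subset of $\mathbb Z_n$. Take the circulant defined by $S$ if $k=d$, and its complement otherwise. The singular values of $X$ are $0$ and $k^{-1}|\sum_{a\in S}e^{2\pi iab/n}|$ for $b\ne0$. By Hoeffding's comparison theorem \cite{Ho}, the expectation of a convex function of such a sum does not decrease if we sample with replacement. Hence $\|X\|=O(\sqrt{\log n/k})$ with probability $1-o(1)$. Also, the fourth absolute moment of the sum is at most $2d^2$ if $2b\ne0$, and at most $3d^2$ if $2b=0$. So $\E\sC_4(A)\le2nd^2/k^4$, and Markov's inequality completes the proof.
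\end{proof}

Lemma \ref{lem:circ} and Proposition \ref{prop:exp} iii) prove part ii) of Theorem \ref{thm:lower}.

\section{Calculation of the lower bound and completion of the proof of Theorem \ref{thm:lower}}\label{sec:lower}
Fix $A\in\Lambda_n^k$ with $k\ge\sqrt n/\log n$. For a matrix $0\le\beta\le\bar A$, let $|\beta|$ be the sum of its entries. Let $S(\beta)$ be the largest entropy of a random matching with edge probabilities $\beta$. With $h_v=1-\sum_x\beta_{vx}$, put
\[
D(\beta)=S(\beta)+\sum_e\big(\beta_e\log\beta_e-(1-\beta_e)\log(1-\beta_e)\big)+\sum_vh_v\log h_v .
\]
This is the excess of $S$ over its Bethe approximation. It is continuous, and $D(0)=0$.

Suppose that all line sums of $\beta$ are less than $1$. Then $\beta$ is interior to the matching polytope of its support. So the entropy maximizer is a random matching as in Section \ref{sec:match}, and $\partial_eS=-\log t_e$ on the support. Since $t_{uw}=\beta_{uw}/h_{uw}$, we get
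\begin{equation}\label{grad}
\partial_eD=\log\frac{1-\beta_e}{1-\rho_e}\ge\rho_e-\beta_e\ge0 .
\end{equation}
By continuity, $D$ is nondecreasing in every entry, and hence nonnegative.

\medskip\noindent\textbf{Proof of Theorem \ref{thm:lower} i).} We use the parameters
\[
m_0=\lceil n^{0.46}\rceil,\quad m_1=\lceil n^{0.88}\rceil,\quad\delta=n^{-0.42},\quad\eta=n^{-0.21},\quad s_0=n^{-0.1},\quad\ell_0=\lceil n^{0.13}\rceil .
\]
Order the columns, and let $\bar A_m$ be $\bar A$ with its first $m$ columns replaced by zeros. We choose the order so that
\begin{equation}\label{order}
\sum_{w\le m_1}\bar A_{uw}\le\frac{2m_1}n\ \text{ for all rows }u,\qquad W_2(\bar A_{m_1})\ge\Big(1-\frac{8m_1}n\Big)W_2(\bar A).
\end{equation}
A random order has the first property with probability $1-o(1)$, by the Chernoff bound. It has the second with probability at least $3/4$, by Markov's inequality.

\medskip\noindent\textbf{Step 1: the first $m_0$ columns.}
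Gurvits \cite{Gu} proved the following. If $q$ is a homogeneous stable polynomial of degree $m$ in $m$ variables with nonnegative coefficients, then the coefficient of $x_1\cdots x_m$ is at least $m!\,m^{-m}\inf_{x>0}q(x)/\prod x_j$. Apply this with $m=m_0$ to
\[
q(x)=\sum_M\prod_{e\in M}\bar A_e\prod_{u\text{ unmatched}}\Big(\sum_{j\le m_0}\bar A_{uj}x_j\Big),
\]
where $M$ ranges over the matchings that cover exactly the columns $w>m_0$. This polynomial is stable, since it arises from $\prod_u(\bar Ax)_u$ by differentiating in those $x_w$ and setting them to zero. The coefficient in question is $\per\bar A$.

Put $a_u=\sum_{j\le m_0}\bar A_{uj}$. The Gibbs variational principle and Jensen's inequality give
\begin{align*}
\log q(x)&\ge S(\bar A_{m_0})-(n-m_0)\log k+\sum_ua_u\log\sum_{j\le m_0}\bar A_{uj}x_j\\
&\ge S(\bar A_{m_0})-(n-m_0)\log k+\sum_ua_u\log a_u+\sum_{j\le m_0}\log x_j .
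\end{align*}
Hence $\log\per\bar A\ge\log(m_0!/m_0^{m_0})+D(\bar A_{m_0})+(n-m_0)(k-1)\log(1-1/k)$. Using Stirling's formula and $(k-1)\log(1-1/k)\ge-1+\frac1{2k}+\frac1{6k^2}$, we obtain
\begin{equation}\label{step1}
\log\cL(A)\ge D(\bar A_{m_0})-\frac12\log\frac n{m_0}+\frac n{2k}+\frac\nu6-O(n^{-0.03}).
\end{equation}
If $D(\bar A_{m_0})\ge\log^3n$, the theorem follows. So assume the opposite.

\medskip\noindent\textbf{Step 2: regularization.}
Section \ref{sec:match} requires all $\delta_v$ to be small. To arrange this, put $A'_m=(1-1/n)\bar A_m$ and, for $0\le Q\le A'_{m_0}$, define
\[
D_*(Q)=\min_{0\le\beta\le Q}\big\{D(\beta)+\delta|Q-\beta|\big\}.
\]
Then $0\le D_*\le D$. Also $D_*$ is nondecreasing, as one sees by replacing a minimizer for $Q$ by its entrywise minimum with a smaller matrix.

Let $\beta$ be a minimizer for $Q$, and consider the random matching with edge probabilities $\beta$, on the graph from which the zero columns of $Q$ are deleted. We have
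\begin{equation}\label{removed}
|Q-\beta|\le r:=\delta^{-1}\log^3n=n^{0.42}\log^3n .
\end{equation}
Minimality gives $\partial_eD\le\delta$ on the support of $\beta$. By \eqref{grad} and \eqref{rho}, every $\delta_v$ is at most $\delta+1/k\le2\delta$. So Proposition \ref{prop:gain} applies, with $\alpha=1/k$.

Let $Q(s)$ arise from a fixed matrix by multiplying the columns in a set $K$ by $s$. The function $G(s)=D_*(Q(s))$ is nondecreasing, so $G(1)-G(s_0)\ge\int_{s_0}^1G'(s)\,ds$. Let $\beta$ be a minimizer for $Q(s)$. Multiplying its columns in $K$ by $1-\epsilon$ gives a competitor for $Q((1-\epsilon)s)$. By \eqref{grad}, wherever $G$ is differentiable,
\begin{equation}\label{rate}
sG'(s)\ge\sum_{j\in K}\big(g_j+\delta|Q(s)_j-\beta_j|\big).
\end{equation}

\medskip\noindent\textbf{Step 3: the columns $m_0<m\le m_1$.}
Let $Q(s)$ be $A'_{m-1}$ with column $j=m$ multiplied by $s$, and put $s'=|\beta_j|$. By \eqref{removed}, $N_\row\le m+1+r$ and $N_\col\le1+r$. By \eqref{order} and \eqref{removed},
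\[
\sum_u\beta_{uj}h_u\le3m_1/n+r/k=O(n^{-0.07}).
\]
Since $\sqrt{r/m_0}\le n^{-0.02}\log^2n$, Proposition \ref{prop:gain} i) gives
\[
g_j\ge\frac{s'^2-Cn^{-0.02}\log^2n}m-\frac{C\delta}k .
\]
The other term in \eqref{rate} is $\delta((1-1/n)s-s')$, and $\delta\ge2/m$. So $sG'(s)$ satisfies the same lower bound with $s$ in place of $s'$. Divide by $s$, integrate over $[s_0,1]$ and sum over $m$. As $m_1\delta/k=O(n^{-0.04}\log n)$, we get
\begin{equation}\label{step3}
D_*(A'_{m_0})-D_*(A'_{m_1})\ge\frac12\log\frac{m_1}{m_0}-O(n^{-0.015}).
\end{equation}

\medskip\noindent\textbf{Step 4: the remaining columns.}
Now let $Q(s)=sA'_{m_1}$ with $s_0\le s\le1$. We estimate the terms of Proposition \ref{prop:gain} ii) with $\ell\le\ell_0$.

All diagonal entries of positive powers of $\beta^T\beta$ and $\beta\beta^T$ are at most $1/k$, and $\|\beta\|\le1$. So $\tr(\beta^T\beta)^2\le W_2(\beta)+2\nu$. For $\ell\ge3$, each of the $\ell$ coincidences forbidden in $W_\ell$ splits the walk into two closed walks, one of length at least $4$. It therefore has weight at most $k^{-1}\tr(\beta^T\beta)^2$. Thus
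\[
W_\ell(\beta)\ge\|\beta\|^{2\ell}-\frac\ell k\big(W_2(\beta)+2\nu\big)\qquad(\ell\ge3).
\]
Further, \eqref{removed} gives $W_2(\beta)\ge W_2(Q(s))-4r/k$ and
\[
\|\beta\|^2\ge\frac{|\beta|^2}{n(n-m_1)}\ge s^2\Big(1-\frac{m_1}n\Big)(1-\eta).
\]
We insert these bounds and \eqref{order} into \eqref{rate}. Since $\ell_0\eta=O(n^{-0.08})$ and $\ell_0^2/k=O(n^{-0.23})$, the result is
\[
sG'(s)\ge\big(1-O(n^{-0.12})\big)s^4W_2(\bar A)+\big(1-O(n^{-0.08})\big)\sum_{\ell=3}^{\ell_0}s^{2\ell}\Big(1-\frac{m_1}n\Big)^\ell-O(n^{-0.07}).
\]
Divide by $s$ and integrate. We have $\sum_{\ell\ge3}(1-m_1/n)^\ell/2\ell=\frac12\log(n/m_1)-\frac34+O(m_1/n)$, and the terms with $\ell>\ell_0$ are negligible. Hence
\begin{equation}\label{step4}
D_*(A'_{m_1})\ge\frac{1-n^{-0.1}}4W_2(\bar A)+\frac12\log\frac n{m_1}-\frac34-O(n^{-0.06}).
\end{equation}

Finally, $W_2(\bar A)\ge\tr(\bar A^T\bar A)^2-2\nu=1+\sC_4(A)-2\nu$, and $D(\bar A_{m_0})\ge D_*(A'_{m_0})$. Adding \eqref{step1}, \eqref{step3} and \eqref{step4} gives
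\[
\log\cL(A)\ge\frac n{2k}+\frac\nu6-\frac34+\frac14\big(1+\min\{\sC_4(A),\log^3n\}-2\nu\big)-O(n^{-0.015}).
\]
This is the required bound.\hfill$\square$

\section{Proof of minimality of designs}\label{sec:ryser}
Suppose that $\Lambda_n^k$ contains a design $A_0$, and let $d=\min(k,n-k)$. If $d\le1$, every matrix in $\Lambda_n^k$ is a design, so assume $d\ge2$. The complement of a design is a design. Hence $\lambda=d(d-1)/(n-1)$ is a positive integer, and so $n\le d^2$ and $\lambda\le d/2$.

For $A\in\Lambda_n^k$, let $B\in\Lambda_n^d$ be $A$ if $k=d$ and $J-A$ otherwise. Put $Y=B/d-J/n$, so that $X=\pm(d/k)Y$. Define
\[
E=BB^T-(d-\lambda)I-\lambda J,\qquad E'=B^TB-(d-\lambda)I-\lambda J .
\]
These are integer matrices with zero diagonals and zero line sums. They have the same squared Frobenius norm $q$, and $q=0$ exactly when $A$ is a design. With $\Pi=I-J/n$ and $s=(d-\lambda)/d^2\in[1/2d,1/d]$,
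\begin{equation}\label{YY}
YY^T=s\Pi+E/d^2,\qquad Y^TY=s\Pi+E'/d^2 .
\end{equation}
Quantities with subscript $0$ refer to $A_0$. From \eqref{YY},
\begin{equation}\label{excess}
\sC_4(A)-\sC_4(A_0)=q/k^4,\qquad\|X\|^2\le1/k+\sqrt q/k^2 .
\end{equation}

The first lemma says that a matrix which is not a design cannot be too close to one.

\begin{lemma}\label{lem:gap}
If $q>0$, then $q\ge d/4$.
\end{lemma}
\begin{proof}
We have $EB=BE'$. So $|(EB)_{uw}|$ is at most $\sum_{u'}|E_{uu'}|$ and at most $\sum_{w'}|E'_{w'w}|$. Multiply these two bounds and sum over $u,w$. Since $E$ and $E'$ are integral, this gives $\|EB\|_F^2\le q^2$. On the other hand, $\|EB\|_F^2=(d-\lambda)q+\tr E^3\ge dq/2-q^{3/2}$. Thus $d/2\le q+\sqrt q\le2q$.
\end{proof}

The second lemma says that the signed $4$-cycle dominates every other term. Put $\sigma=\|Y\|$ and $\Delta=q/d^4+d^{-3}$, and note that $1/2d\le\sigma^2\le1$.

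\begin{lemma}\label{lem:diagram}
For every connected bipartite multigraph $F$ other than the $4$-cycle,
\[
|\hom(F,Y)-\hom(F,Y_0)|\le C_F\,\sigma\Delta .
\]
\end{lemma}
\begin{proof}
We use induction on the number of edges. For the $4$-cycle the difference is $q/d^4$, so the weaker bound $O(\Delta)$ holds for all smaller connected graphs. These also satisfy $|\hom|=O(n)$, by \eqref{tree}. Hence the difference is $O(n\Delta)$ for a smaller graph with two components. If $F$ is a single vertex or has a leaf, the difference is zero. Otherwise let $g\ge1$ be its cyclomatic number.

\smallskip\noindent\textbf{Case 1: $F$ has parallel edges.} The entries of $Y$ and of $Y_0$ satisfy
\begin{equation}\label{square}
Y_{uw}^2=\Big(\frac1d-\frac2n\Big)Y_{uw}+\frac1n\Big(\frac1d-\frac1n\Big).
\end{equation}
So $\hom(F,\cdot)$ is a combination of the graphs with one and with two of the parallel edges deleted. The coefficients are $O(1/d)$ and $O(1/dn)$, and the difference is $O(\Delta/d)$. From now on $F$ is simple.

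\smallskip\noindent\textbf{Case 2: $g=1$.} The eigenvalues of $YY^T$ on $\one^\perp$ are $s+e_i\in[0,\sigma^2]$, where $\sum e_i=0$ and $\sum e_i^2=q/d^4$. By Taylor's theorem, the difference for the cycle of length $2\ell$ is $O(\sigma^{2\ell-4}q/d^4)$.

\smallskip\noindent\textbf{Case 3: $g=2$.} We use \eqref{g2} with $Y$ in place of $X$. Write $Q_a=Q_a^0+R_a$, where $Q_a^0$ is $s^{a/2}\Pi$ for even $a$, and is $s^{(a-1)/2}Y$ or its transpose for odd $a$. All these matrices have zero line sums and entries $O(1/d)$. By \eqref{YY}, $R_1=0$ and $\|R_a\|_F=O(\sigma^{a-2}\sqrt q/d^2)$. By Case 2, $\tr R_a$ (for even $a$) and the inner product of $R_a$ with $Y$ (for odd $a$) are $O(q/d^4)$.

In a theta graph the three lengths have the same parity. The term with no factor $R$ is the same for $Y$ and $Y_0$. Terms with at least two factors $R$ are $O(q/d^5)$, by the Cauchy--Schwarz inequality. Terms with one factor $R$ are $O(q/d^5)$ too. For odd lengths this follows from \eqref{square}, and for even lengths from the fact that the entrywise square of $\Pi$ is $(1-2/n)I+J/n^2$.

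In a figure-eight or a dumbbell we have $a,b\ge4$. The vector $f_a$ is the diagonal of $R_a$ plus a constant vector with entries $O(1/d)$ that does not depend on $Y$. As $Q_c$ annihilates constants, the difference is
\[
O\big((|\tr R_a|+|\tr R_b|)/d+\|R_a\|_F\|R_b\|_F\big)=O(\sigma\Delta).
\]

\smallskip\noindent\textbf{Case 4: $g\ge3$ and some vertex $x$ has degree $2$.} Say that the neighbours of $x$ are rows. Summing over the label of $x$ and using \eqref{YY},
\[
\hom(F,Y)=s\hom(F',Y)-\frac sn\hom(F-x,Y)+d^{-2}\sum_{u,u'}E_{uu'}H_{uu'} .
\]
Here $F'$ is $F-x$ with the two neighbours identified, and $H_{uu'}$ is the sum for $F-x$ with their labels fixed to $u,u'$. The first two terms contribute $O(\Delta/d)$ to the difference. The graph $F-x$ has a spanning forest of two trees, one containing each neighbour, and exactly $g$ edges lie outside this forest. So $H_{uu'}=O(d^{-g})$. Since $\sum|E_{uu'}|\le q$, the last term is $O(q/d^5)$.

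\smallskip\noindent\textbf{Case 5: all degrees are at least $3$.} It suffices to show that $\hom(F,Y)=O(\Delta/d)$, since the same bound then applies to $Y_0$. If $g\ge6$, then \eqref{tree} gives $O(n/d^6)=O(d^{-4})$. If $g\le5$, then $F$ has at most $8$ vertices, and it is $K_{3,3}$ or the cube.

Put $\Theta_{uvx}=\sum_wY_{uw}Y_{vw}Y_{xw}$ and $\Sigma=\sum_{u,v,x}|\Theta_{uvx}|^3$. Then $|\hom(K_{3,3},Y)|\le\Sigma$. For the cube, the Loomis--Whitney inequality gives the bound $\Sigma^{4/3}$. To estimate $\Sigma$, note that
\[
\sum_{u,v,x}\Theta_{uvx}^2=\sum_{w,w'}(Y^TY)_{ww'}^3\le\frac n{d^3}+\frac q{d^5},\qquad\sum_x\Theta_{uvx}^2\le\sum_wY_{uw}^2Y_{vw}^2\le d^{-3}.
\]
Also $|\Theta_{uuu}|\le d^{-2}$. For $u\ne v$, the bounds $|Y_{uw}|\le B_{uw}/d+1/n$ and $\lambda\le d^2/n$ give
\[
|\Theta_{uvx}|\le\frac1d\sum_w|Y_{uw}Y_{vw}|\le\frac4{dn}+\frac{|E_{uv}|}{d^3}.
\]
Therefore
\[
\Sigma\le\frac n{d^6}+\frac{12}{dn}\Big(\frac n{d^3}+\frac q{d^5}\Big)+\frac{3q}{d^6}=O\Big(\frac1{d^4}+\frac q{d^6}\Big).
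\]
This is $O(\Delta/d)$. It is also $O(1)$, because $q/d^4\le\|Y\|_F^2\le n/d$. So $\Sigma^{4/3}=O(\Delta/d)$ as well.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:ryser}.}
Let $A$ be a minimizer, and suppose that $q>0$. We have $k\ge d\ge\sqrt n$, $\|X_0\|^2\le1/k$ and $\sC_4(A_0)\le\nu\le1$. Compare Theorem \ref{thm:lower} i) for $A$ with Proposition \ref{prop:exp} iii) for $A_0$. This gives $\sC_4(A)-\sC_4(A_0)\le5n^{-1/100}$. By \eqref{excess}, $\|X\|\le n^{-1/500}$. So Proposition \ref{prop:exp} i) applies to both matrices.

The coefficients $c_1,c_2,c_3$ are the same for $X$ and $X_0$. By \eqref{c4} and \eqref{excess}, $c_4(X)-c_4(X_0)=q/4k^4$. Lemma \ref{lem:gap} gives $\Delta\le5q/d^4$. So for $5\le j\le j_0$, Lemma \ref{lem:diagram} gives
\[
|c_j(X)-c_j(X_0)|\le C(d/k)^5\sigma\Delta\le C\|X\|\,q/k^4=o(q/k^4).
\]
Hence $\log m_X(z)-\log m_{X_0}(z)\ge q/(100k^4)\ge n^{-5}$ for $1/2\le z\le2$. Both functions $m_X$ and $m_{X_0}$ are positive there. Integrating,
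\[
\cL(A)\ge(1+n^{-5})\cL(A_0)-O(e^{-cn})>\cL(A_0),
\]
since $\cL(A_0)\ge1$. This contradicts the minimality of $A$.\hfill$\square$

\section{Proof of monotonicity}\label{sec:minc}
\noindent\textbf{Proof of Theorem \ref{thm:minc}.}
Let $1\le k<n$. We distinguish three ranges.

\smallskip\noindent\textbf{Case 1: $k<\sqrt n/\log n$.}
For $2\le K\le n$, the average of the permanent over $\Lambda_n^K$ is $(e^{-1/2}+o(1))K^{2n}/\binom{Kn}n$; see Greenhill, Hasheminezhad, Iliffe and McKay \cite[Section 4]{GHIM}. Put $b_K=(1-1/K)^{K-1}$, with $b_1=1$. Stirling's formula then gives $\mu(n,k+1)\le C\sqrt n\,b_{k+1}^n$, while $\mu(n,k)\ge b_k^n$ by \eqref{schrijver}. Since $\log b_K=-1+\sum_{i\ge1}K^{-i}/(i(i+1))$,
\[
\log\frac{\mu(n,k)}{\mu(n,k+1)}\ge\frac n{2k(k+1)}-\frac12\log n-O(1)>0 .
\]

In the other two cases, let $A$ be a minimizer in $\Lambda_n^k$ and put $p=k/n$. By the Cauchy--Schwarz inequality,
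\begin{equation}\label{flat}
\sC_4(A)\ge\sC_2(A)^2/n=\nu(1-p)^2 .
\end{equation}

\smallskip\noindent\textbf{Case 2: $n^{-1/200}\le\nu\le\log^2n$.}
Here $p=o(1)$ and $\varphi(n,k)-\varphi(n,k+1)=(\frac12-o(1))\nu$. Theorem \ref{thm:lower} and \eqref{flat} give
\[
\log\frac{\mu(n,k)}{\mu(n,k+1)}\ge\Big(\frac12+\frac14-0.53-o(1)\Big)\nu-2n^{-1/100}>0 .
\]

\smallskip\noindent\textbf{Case 3: $\nu<n^{-1/200}$.}
The two parts of Theorem \ref{thm:lower} show that $\|X\|^4\le\sC_4(A)\le3n^{-1/200}$. So Proposition \ref{prop:exp} applies to $A$. It also applies to the matrix $A'\in\Lambda_n^{k+1}$ given by Lemma \ref{lem:circ}, whose centered form we call $X'$. We have
\[
\sC_4(A')-\nu(1-p)^2\le\nu\Big(2.1\min\Big\{1,\frac{(1-p)^2}{p^2}\Big\}-(1-p)^2\Big)\le1.85\,\nu,
\]
the maximum being attained at $p=1/2$. When $k$ is replaced by $k+1$, the quantities $\nu(1-p)(1-2p)$ and $\nu(1-p)^2$ change by $O(\nu/k)$. So Proposition \ref{prop:exp} ii) and \eqref{flat} give
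\[
\log m_X(z)-\log m_{X'}(z)\ge\Big(\frac{z^2}2-\frac{1.85z^4}4-o(1)\Big)\nu\ge\frac\nu{40}
\]
for $|z-1|\le\varepsilon$, where $\varepsilon$ is a small constant. Since $\nu\ge1/n$ and $\cL(A')\ge1$, Proposition \ref{prop:exp} i) yields $\cL(A)>\cL(A')$. Hence $\mu(n,k)>\mu(n,k+1)$.\hfill$\square$

\section{Appendix}
\subsection{Gaussian integrals and the proof of Lemma \ref{lem:zero}}
The idea is to sum the signed cycles into a determinant first. What remains is small enough for a cluster expansion.

By Takagi's factorization, a complex symmetric matrix $K$ can be written as $MM^T$, where $\|M\|^2=\|K\|$ and $M$ has the same range as $K$. Let $\E_K$ denote expectation over $\phi=Mg$, with $g$ a real standard Gaussian vector. Suppose that $H$ is entire and $|H(\phi)|\le Ce^{C\|\phi\|^2}$. For small $\|K\|$, the quantity $\E_KH$ is given by Wick's formula and is holomorphic in $K$. The identity
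\begin{equation}\label{shift}
\E_K\big[e^{-\phi^T\phi/2}H(\phi)\big]=\det(I+K)^{-1/2}\,\E_{\tilde K}H,\qquad\tilde K=K(I+K)^{-1},
\end{equation}
holds for real positive definite $K$, and hence for all $K$ of small norm.

\medskip\noindent\textbf{Proof of Lemma \ref{lem:zero}.}
We may assume $\gamma\le1$. Put $r_0=\lceil1/\gamma\rceil$ and $\gamma'=\gamma/(10r_0)$, let $|z|\le n^{\gamma'}$, and take
\[
K=z\begin{pmatrix}0&X\\X^T&0\end{pmatrix}.
\]
Wick's formula gives $m_X(z)=\E_K\prod_x(1+\phi_x)$, where $x$ ranges over all $2n$ vertices. Since $K\one=0$, we have $\sum_x\phi_x=0$. So \eqref{shift} gives
\[
m_X(z)=\det(I+K)^{-1/2}\,\E_{\tilde K}\prod_xU(\phi_x),\qquad U(\phi)=(1+\phi)e^{-\phi+\phi^2/2}=1+O(\phi^3).
\]
The determinant factor is nonzero and at most $e^{Cn}$ in absolute value. We have $\|\tilde K\|\le\varrho:=2n^{-\gamma/2}$. The absolute row sums of $K^r$ are at most $\min\{(2|z|)^r,\sqrt{2n}\,\|K\|^r\}$. Use the first bound for $r\le r_0$ and the second for $r>r_0$. This shows that the absolute row sums of $\tilde K$ are at most $\Lambda:=Cn^{\gamma/10}$. Note that $\Lambda\varrho^{1/4}\to0$.

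The forest formula \cite{BK,AR} states that $\E_{\tilde K}\prod_xU(\phi_x)$ is the sum of $\prod_V\zeta(V)$ over all partitions of the vertices into blocks $V$, where
\[
\zeta(V)=\sum_{\tau\text{ tree on }V}\ \prod_{xy\in\tau}\tilde K_{xy}\int_{[0,1]^\tau}\E_{s\circ\tilde K}\prod_{x\in V}U^{(d_x)}(\phi_x)\,ds .
\]
Here $d_x$ is the degree of $x$ in $\tau$, and $\circ$ is the entrywise product of matrices indexed by $V$. The matrix $s$ has unit diagonal, and $s_{xy}$ is the smallest integration variable on the path from $x$ to $y$. It is positive semidefinite, so $\|s\circ\tilde K\|\le\varrho$. In particular, for $|V|=p$,
\[
\E_{s\circ\tilde K}\exp\Big(\sum_{x\in V}\frac{|\phi_x|^2}{4\varrho}\Big)\le2^{p/2}.
\]

Cauchy's estimate gives $|U^{(i)}(\phi)|\le C\,i!\,e^{2|\phi|^2}$ for all $i$. Since $U'(0)=U''(0)=0$, we also have $|U^{(i)}(\phi)|\le C\sqrt\varrho\,e^{|\phi|^2/4\varrho}$ for $i=1,2$. At least half the vertices of a tree have degree at most $2$. So for $p\ge2$, the expectation in $\zeta(V)$ is at most $C^p\varrho^{p/4}\prod_xd_x!$ in absolute value.

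There are $(p-2)!/\prod(d_x-1)!$ labelled trees with given degrees, and the sum of $\prod d_x$ over all degree sequences is at most $C^p$. Summing the positions of the vertices from the leaves inward, we get for every vertex $x$
\[
\sum_{V\ni x,\ |V|=p}|\zeta(V)|\le(C\Lambda\varrho^{1/4})^p\qquad(p\ge2).
\]
Also $\zeta(\{x\})=1+o(1)$, uniformly in $x$. Put $w(V)=\zeta(V)/\prod_{x\in V}\zeta(\{x\})$ for $|V|\ge2$. Then $\sum_{V\ni x}|w(V)|e^{|V|}\le1$ for every $x$. By the Koteck\'y--Preiss criterion \cite{KP}, the sum of $\prod w(V)$ over all families of disjoint sets is then nonzero, and its absolute value is at most $e^{2n}$. Multiplying by $\prod_x\zeta(\{x\})$ and by the determinant factor completes the proof.\hfill$\square$

\end{document}
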